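# ON THE STABILITY OF LARGE LANDAU SOLUTIONS OF THE NAVIER-STOKES EQUATIONS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

We consider a viscous fluid in $\mathbb R^3$ driven by a constant point force $b\in\mathbb R^3$:
$$
u_t-\Delta u+\operatorname{div}(u\otimes u)+\nabla p=b\,\delta,\qquad \operatorname{div}u=0. \tag{1}
$$
For each $b$ there is an explicit steady solution, the jet found by Landau [L]. With $r=|x|$ and a parameter $\beta\in\mathbb R^3$, $|\beta|<1$, it is
$$
U(x)=\frac{2(1-|\beta|^2)\,x}{(r-\beta\cdot x)^2}-\frac{2\,(x/r-\beta)}{r-\beta\cdot x}. \tag{2}
$$
The classical formula for the force ([B], p. 209) can be written as
$$
b=16\pi\beta\sum_{k\ge0}\Big(\frac43-\frac1{2k+3}\Big)|\beta|^{2k}. \tag{3}
$$
Thus $\beta\to b$ is a diffeomorphism of the unit ball onto $\mathbb R^3$, and we also write $U=U^b$. Šverák [Sv] proved that these are the only $(-1)$-homogeneous steady solutions which are smooth away from the origin.

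Our subject is the stability of $U^b$ as a solution of (1). If $u=U+w$ and $\mathbb P$ is the Helmholtz projection, the equation for the perturbation is
$$
w(t)=e^{t\Delta}w_0-\int_0^te^{(t-s)\Delta}\,\mathbb P\operatorname{div}\,(U\otimes w+w\otimes U+w\otimes w)(s)\,ds. \tag{4}
$$

For small $|b|$ the problem is well understood. After the work of Cannone and Karch [CK] on small singular solutions, Karch and Pilarczyk [KP] proved asymptotic stability under arbitrary $L^2$ perturbations; see also [KPS]. Li, Zhang and Zhang [LZZ] proved asymptotic stability in $L^3$, and Bradshaw and Wang [BW] treated $L^3$ and nearby spaces. Recent extensions concern domains with boundary [BP] and magnetohydrodynamics [DWZ].

As far as we know, all stability results for Landau's solutions assume that $|b|$ is small. The terms containing $U$ scale like the Laplacian, and smallness is what allows the Laplacian to absorb them. We show that this assumption can be dropped, except possibly for a discrete set of values of $|b|$. The norms of $L^q$ and of the weak space $L^{q,\infty}$ are denoted by $\|\cdot\|_q$ and $\|\cdot\|_{q,\infty}$.

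**Theorem 1.** *There is a set $E\subset(0,\infty)$, with at most finitely many points in each bounded interval, such that $U^b$ is asymptotically stable whenever $|b|\notin E$. More precisely, for such $b$ there are $q\in(3,6)$, $\varepsilon>0$ and $C$ for which the following holds, with $\gamma=\frac12-\frac3{2q}>0$.*

*(i) If $\operatorname{div}w_0=0$ and $\|w_0\|_{3,\infty}\le\varepsilon$, then (4) has a global solution satisfying*
$$
\|w(t)\|_{3,\infty}+t^{\gamma}\|w(t)\|_{q,\infty}\le C\|w_0\|_{3,\infty},\qquad t>0. \tag{5}
$$
*It is the only solution in $C((0,\infty);L^{q,\infty})$ with $\sup_t t^\gamma\|w(t)\|_{q,\infty}\le C\varepsilon$.*

*(ii) If in addition $w_0\in L^3$, then $w\in C([0,\infty);L^3)$, $\|w(t)\|_3\le C\|w_0\|_3$, and $\|w(t)\|_3\to0$ as $t\to\infty$.*

In particular, there is no critical Reynolds number above which Landau's jets are unstable in this sense. We do not know whether $E$ is empty. Also, in contrast with [KP], the perturbation has to be small.

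The proof starts from the main idea of [Sv], that a Landau solution is a metric of curvature one on $S^2$ conformal to the standard metric. In this second metric the linearized steady equations admit an identity which is a sum of squares for every $b$. The identity controls the linearized operator near the singular point, and we deduce that the resolvent problem is Fredholm. Analyticity in $b$ and the scaling symmetry then locate the spectrum.

The linear result is stated in Section 2 and proved in Sections 3 and 4. Theorem 1 is proved in Section 5. Two calculations are placed in the appendices.

## 2. The spectrum of the linearized equation.

Let $\Lambda=\mathbb C\setminus(-\infty,0]$. For $\lambda\in\Lambda$ we consider, in tempered distributions, the equation
$$
\lambda w-\Delta w+\mathbb P\operatorname{div}\,(U\otimes w+w\otimes U)=f. \tag{6}
$$
If $f$ is divergence-free, so is $w$.

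**Theorem 2.** *For each $M>0$ there are $q\in(3,6)$ and a finite set $E_M\subset(0,M]$ such that the following alternative holds for $|b|\le M$.*

*(i) If $|b|\notin E_M$, then (6) has a unique solution $w\in L^{q,\infty}$ for each $\lambda\in\Lambda$ and $f\in L^{q,\infty}$. For $|\arg\lambda|\le\vartheta<\pi$ it satisfies*
$$
|\lambda|\,\|w\|_{q,\infty}\le C(b,q,\vartheta)\,\|f\|_{q,\infty}.
$$

*(ii) If $|b|\in E_M$, then (6) with $f=0$ has a non-trivial solution in $L^{q,\infty}$ for every $\lambda\in\Lambda$.*

So the familiar loss of stability, in which a pair of eigenvalues crosses the imaginary axis, does not occur in these spaces.

This may seem at odds with what is known about jets. The parallel approximation of a strong round jet is unstable (Batchelor and Gill [BG]; see also [SH] for non-parallel effects), and real jets become turbulent. There is no contradiction, since we make no claim about the size of $C$ and $\varepsilon$. Heuristically, a disturbance may be amplified by a very large factor while it travels downstream. But the jet widens, and the amplification of a given frequency eventually stops.

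The space $L^{3,\infty}$ contains the differences of Landau solutions, and $b\to U^b$ is continuous in its norm. Interpolating in (5), we therefore obtain a statement about a sudden change of the force.

**Corollary.** *Let $|b|\notin E$ and let $b'$ be sufficiently close to $b$. Then (1) has a global solution with $u(0)=U^{b'}$ such that $\|u(t)-U^b\|_l\le C_l\,t^{-\frac12+\frac3{2l}}$ for $3<l<q$.*

Convergence in the norm of $L^{3,\infty}$ itself can fail even for small $b$, see [BW].

## 3. Homogeneous solutions of the linearized equations.

In this section we study complex-valued solutions of
$$
-\Delta w+U\nabla w+w\nabla U+\nabla p=0,\qquad\operatorname{div}w=0\qquad\text{in }\mathbb R^3\setminus\{0\}. \tag{7}
$$
We will use the interior estimate for the Stokes system $-\Delta w+\nabla p=\operatorname{div}F$, $\operatorname{div}w=0$, in the form which does not involve the pressure ([ST]):
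$$
\|\nabla w\|_{L^l(B_1)}\le C_l\big(\|F\|_{L^l(B_2)}+\|w\|_{L^1(B_2)}\big),\qquad 1<l<\infty.
$$
By bootstrapping, a local bound for a solution of (7) gives local bounds for all its derivatives, uniformly for bounded $b$.

We call $\sigma\in\mathbb C$ an *exponent* of $U$ if (7) has a non-trivial smooth solution which is homogeneous of degree $\sigma-1$. For $\sigma\ne2$ we normalize the pressure by $(\sigma-2)p=x\cdot\nabla p$. The role of such exponents at a conical point is classical ([Ko]). For small $b$, those which govern the decay at infinity were studied by Jia and Šverák [JS].

**Lemma 1.** *For every $b$, the only exponent on the imaginary axis is $\sigma=0$. The corresponding solutions are the linear combinations of the fields $\partial U/\partial\beta_j$, $j=1,2,3$.*

This is the infinitesimal rigidity conjectured in [Sv], Section 7; see [KT] and [SZ] for related results. For us it is a tool, and we prove it in full.

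*Proof.* We first recall the geometry from [Sv]. Let $|\beta|=\tanh\kappa$ and $c=\cosh\kappa$, let $\theta$ be the angle between $x$ and $\beta$, and set
$$
N=e^{\varphi/2}=(\cosh\kappa-\sinh\kappa\cos\theta)^{-1}.
$$
On $S^2$ the tangential part of $U$ is $v=d\varphi$, and the normal part is $2N^2-2$.

If $\bar g$ is the standard metric, then $g=N^2\bar g$ is the pullback of $\bar g$ by the conformal map given by
$$
\cos\theta'=\frac{\cos\theta-|\beta|}{1-|\beta|\cos\theta}.
$$
In particular $g$ has curvature one. Moreover $N=\cosh\kappa+\sinh\kappa\cos\theta'$, so that in the metric $g$
$$
\nabla^2N=(c-N)\,g,\qquad N\Delta N-|\nabla N|^2=1-N^2. \tag{8}
$$

Write $w=r^{\sigma-1}(a+N^2h\,e)$, where $e=x/r$, $h$ is a function on $S^2$, and $a$ is tangential. We use $\bar g$ to regard $a$ and $v$ as one-forms. *In the rest of this proof all operators, scalar products and integrals are those of $(S^2,g)$.* Let $J$ be the rotation by $\pi/2$, and put
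$$
\eta=\operatorname{div}a,\quad \omega=\operatorname{curl}a,\quad P=v\cdot a,\quad Q=Jv\cdot a,\quad L=-\operatorname{div}(N^2\nabla\,\cdot\,).
$$
By Appendix 1, equations (7) become, for a suitable function $H$,
$$
\begin{aligned}
-N^2J\nabla\omega+\sigma(2N^2-1-\sigma)\,a+\nabla H&=0,\\
Lh+(2N^2-\sigma)P+2\big((\sigma-1)N^2-\sigma^2\big)h+(\sigma-2)N^{-2}H&=0,\\
\eta+(1+\sigma)h&=0.
\end{aligned}\tag{9}
$$
Multiplying the second equation by $-(1+\sigma)$ and taking the curl of the first, we get
$$
\begin{aligned}
L\eta+2\sigma N^2(\eta-P)-2N^2(\eta+P)+\sigma(1+\sigma)P-2\sigma^2\eta+(1+\sigma)(2-\sigma)N^{-2}H&=0,\\
L\omega+2\sigma N^2(\omega+Q)-\sigma(1+\sigma)\,\omega&=0.
\end{aligned}\tag{10}
$$
For $\sigma=0$ the second line is the vorticity equation of Lemma 1 in [Sv].

Since $\operatorname{div}(N^{-2}a)=N^{-2}(\eta-P)$, testing the first equation of (9) with $N^{-2}\bar a$ gives
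$$
\int N^{-2}H\,\overline{(\eta-P)}=\int|\omega|^2+2\sigma|a|^2-\sigma(1+\sigma)N^{-2}|a|^2. \tag{11}
$$

Now let $\sigma=is$ with $s$ real, so that
$$
\sigma(1+\sigma)=is-s^2,\qquad (1+\sigma)(2-\sigma)=2+s^2+is.
$$
We test the two equations (10) with $\overline{\eta-P}$ and $\overline{\omega+Q}$ respectively, add them, eliminate $H$ by (11), and take the real part. The terms with the factor $2\sigma N^2$ drop out, and we are left with
$$
I_0+sI_1+s^2I_2+s^2(3+s^2)\int N^{-2}|a|^2=0, \tag{12}
$$
where
$$
\begin{aligned}
I_0&=\operatorname{Re}\int\overline{(\eta-P)}\,L\eta+\overline{(\omega+Q)}\,L\omega-2N^2(|\eta|^2-|P|^2)+2|\omega|^2,\\
I_1&=-\operatorname{Im}\int P\bar\eta+Q\bar\omega,\\
I_2&=\operatorname{Re}\int2|\eta|^2+2|\omega|^2-3P\bar\eta+Q\bar\omega+|P|^2-2|a|^2.
\end{aligned}
$$

Let $\Sigma_{ij}=\nabla_ia_j+\nabla_ja_i-\eta\,g_{ij}$ and $|\Sigma|^2=\frac12\Sigma_{ij}\overline{\Sigma^{ij}}$. In Appendix 2 we show that for every smooth one-form $a$
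$$
\begin{aligned}
I_0&=\int N^2|\nabla\eta+2a|^2+N^2|\nabla\omega|^2+(1+N^2)|\Sigma|^2,\\
I_1&=\operatorname{Im}\int\Sigma(v,\bar a),\\
I_2&=\int|\Sigma|^2+|\eta-\tfrac12P|^2+|\omega-\tfrac12Q|^2+\tfrac14|v|^2|a|^2.
\end{aligned}\tag{13}
$$
As $\Sigma$ is symmetric and trace-free, $|\Sigma(v,\bar a)|\le|\Sigma||v||a|$. Hence
$$
|sI_1|\le\int|\Sigma|^2+\tfrac14s^2|v|^2|a|^2,
$$
and (12) and (13) imply
$$
\int N^2|\nabla\eta+2a|^2+s^2(3+s^2)N^{-2}|a|^2\le0.
$$

If $s\ne0$, then $a=0$, and $h=0$ by (9). If $s=0$, then $a=-\frac12\nabla\eta$, $h=-\eta$ and $\Delta\eta=-2\eta$. The solution is then determined by a first spherical harmonic of $(S^2,g)$, so the space of solutions has dimension at most three.

For any solution of (7), the flux
$$
\Phi(w)=\int_{|x|=R}\big(U\otimes w+w\otimes U+pI-\nabla w-\nabla w^T\big)\,e\,dS,
$$
a Euclidean surface integral, is independent of $R$. The momentum flux of $U$ is $b$, and differentiation gives $\Phi(\partial U/\partial\beta_j)=\partial b/\partial\beta_j$. By (3) these three vectors are independent. The fields $\partial U/\partial\beta_j$ therefore form a basis, and the lemma is proved.

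We note for the next proof that $\Phi$ is injective on the solutions with $\sigma=0$.

**Lemma 2.** *For each $M$ there is $\tau_0>0$ such that no $U^b$ with $|b|\le M$ has an exponent with $0<\operatorname{Re}\sigma<\tau_0$.*

*Proof.* Otherwise there are $b_j\to b$ and exponents $\sigma_j$ of $U^{b_j}$ with $0<\operatorname{Re}\sigma_j\to0$. Normalize the corresponding solutions by $\max_{S^2}|w_j|=1$.

The $w_j$ are locally uniformly bounded in $\mathbb R^3\setminus\{0\}$, and hence so are their derivatives. Since $x\cdot\nabla w_j=(\sigma_j-1)w_j$, the $\sigma_j$ are bounded. Along a subsequence, the $w_j$ and their pressures converge smoothly to a non-trivial homogeneous solution $w$ for $U^b$. Its exponent is imaginary, hence zero by Lemma 1.

The integral defining $\Phi(w_j)$ is proportional to $R^{\sigma_j}$ and is independent of $R$, so it vanishes. Thus $\Phi(w)=0$, which forces $w=0$. This is a contradiction.

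**Lemma 3.** *Assume that $U$ has no exponent with real part $\tau$. Then each solution of (7) with $|w(x)|\le C|x|^{\tau-1}$ vanishes.*

*Proof.* These solutions form a Banach space $\mathcal N$ with the norm $\sup|x|^{1-\tau}|w|$. By scaling and the interior estimates, $D=x\cdot\nabla+1-\tau$ is a bounded operator on $\mathcal N$. It generates the group of isometries $w\to e^{(1-\tau)t}w(e^tx)$.

If $\mathcal N\neq\{0\}$, the spectrum of $D$ is therefore a non-empty subset of the imaginary axis. Each of its points is a boundary point, and so an approximate eigenvalue. Choose $s\in\mathbb R$ and $w_j$ of norm one with $(D-is)w_j\to0$ in $\mathcal N$.

After applying the isometries, we can assume $\max_{S^2}|w_j|\ge\frac12$. A subsequence converges smoothly on compact sets to a solution $w\ne0$ with $Dw=isw$. Then $\tau+is$ is an exponent, contrary to the assumption.

*Remark.* Lemma 3 is a version of Beurling's classical argument, which extracts a pure exponential from the translates of a bounded function.

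## 4. Proof of Theorem 2.

Fix $M$ and choose $0<\tau<\min(\tau_0,\frac12)$. Put $\alpha=1-\tau$ and $q=3/\alpha\in(3,6)$. Throughout this section $|b|\le M$. We use two spaces of complex vector fields,
$$
X=\{w:\ |x|^\alpha w\in L^\infty\}\ \subset\ Y=L^{q,\infty}.
$$

For $\lambda\in\Lambda$ the kernel of $(\lambda-\Delta)^{-1}\mathbb P$ is
$$
\frac{e^{-\sqrt\lambda\,r}}{4\pi r}\,I+\nabla^2\,\frac{1-e^{-\sqrt\lambda\,r}}{4\pi\lambda r}.
$$
Let $G_\lambda$ be its gradient, and let $G_0$ be the gradient of the Stokes kernel $\frac1{4\pi r}I-\frac1{8\pi}\nabla^2r$. For $\lambda=0$ or $|\arg\lambda|\le\vartheta<\pi$ we have
$$
|G_\lambda|\le\frac C{r^2(1+|\lambda|r^2)},\qquad|\nabla G_\lambda|\le\frac C{r^3},\qquad|G_\lambda-G_0|\le C\min(|\lambda|,r^{-2}). \tag{14}
$$
For $|\lambda|r^2\ge1$ this follows by differentiation. For $|\lambda|r^2\le1$ we expand the exponentials, noting that the term of first order in $\sqrt\lambda$ in the kernel is constant in $x$.

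Set
$$
K_\lambda w=G_\lambda*(U\otimes w+w\otimes U),\qquad T_\lambda=I+K_\lambda.
$$
For $w\in Y$, equation (6) is equivalent to $T_\lambda w=(\lambda-\Delta)^{-1}f$.

The function $y\to|x-y|^{-2}|y|^{-1}$ belongs to $L^l$ for all $1<l<\frac32$. Hence it belongs to the Lorentz space $L^{q',1}$, where by scaling its norm is $C|x|^{-\alpha}$. Therefore
$$
\|K_\lambda w\|_X\le C\|w\|_Y. \tag{15}
$$

We record three further properties of $K_\lambda$.

- By (14), the fields $K_\lambda w$ with $\|w\|_X\le1$ and $|b|\le M$ are equicontinuous on compact subsets of $\mathbb R^3\setminus\{0\}$.
- By (14) and Cauchy's estimates, $K_\lambda:Y\to X$ is holomorphic in $\lambda\in\Lambda$. It is also norm continuous in $b$.
- The dilations $D_\rho w=\rho^\alpha w(\rho x)$ are isometries of $X$ and $Y$, and the homogeneity of $U$ gives

$$
T_{\rho^2\lambda}=D_\rho T_\lambda D_\rho^{-1},\qquad\rho>0. \tag{16}
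$$

**Lemma 4.** *$T_0$ is invertible on $X$.*

*Proof.* For $b=0$ we have $T_0=I$. By the method of continuity it is enough to show that $\|w\|_X\le C\|T_0w\|_X$, uniformly for $|b|\le M$.

If this fails, there are $b_j\to b$ and $w_j$ with $\|w_j\|_X=1$ and $T_0^{b_j}w_j\to0$. The continuous fields $z_j=-K_0^{b_j}w_j$ satisfy $z_j-w_j\to0$ in $X$. As $T_0$ commutes with the dilations, we can assume $\max_{S^2}|z_j|\ge\frac12$.

A subsequence of $z_j$ converges locally uniformly away from the origin to some $w\in X$, $w\ne0$. Dominated convergence gives $w+K_0w=0$. Then $w$ solves (7) and $|w|\le|x|^{\tau-1}$, which contradicts Lemmas 2 and 3.

**Lemma 5.** *For $\lambda\in\Lambda$ the operator $T_\lambda$ is Fredholm of index zero on $X$.*

*Proof.* Let $\chi$ denote multiplication by the characteristic function of the unit ball. By (14), each of the operators
$$
K_\lambda(1-\chi),\qquad(K_\lambda-K_0)\chi,\qquad(1-\chi)K_0\chi,\qquad\chi K_0(1-\chi)
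$$
maps the unit ball of $X$ into fields bounded by $C(1+r)^{-1-\alpha}$. This bound is $o(r^{-\alpha})$ both as $r\to0$ and as $r\to\infty$. Together with the equicontinuity, which we apply before the outer cut-off, this shows that the four operators are compact on $X$.

The first two show that $T_\lambda$ equals $T_0\chi+(1-\chi)$ modulo compact operators. The last two show that $\chi$ commutes with $T_0$, and hence with $T_0^{-1}$, modulo compact operators. Since $\chi^2=\chi$, the operator $T_0^{-1}\chi+(1-\chi)$ is a two-sided inverse of $T_\lambda$ modulo compact operators.

The index is zero because $T_\lambda$ depends continuously on $b$ and equals $I$ for $b=0$. The lemma is proved.

We will use the analytic Fredholm theorem ([GGK], Section XI.8) twice, in the following form. *A holomorphic family of Fredholm operators on a connected open set $\Omega\subset\mathbb C$ which is invertible at one point is invertible outside a set with no accumulation point in $\Omega$.*

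We first fix $\lambda=1$ and vary the jet. By rotation we can take $\beta=ze_3$ with $0\le z\le z_M<1$, where $z_M$ corresponds to $|b|=M$. Replacing $|\beta|^2$ by $z^2$ in (2), we see that $T_1$ extends holomorphically to $|z|<1$.

By Lemma 5 and the openness of the Fredholm property, this family is Fredholm in a connected neighborhood of $[0,z_M]$. At $z=0$ it is the identity. So there are only finitely many values $|b|\le M$ for which $T_1$ is not invertible on $X$. We let $E_M$ be the set of these values.

We now fix $b$ and vary $\lambda$. The set of $\lambda\in\Lambda$ for which $T_\lambda$ is not invertible on $X$ is either all of $\Lambda$ or discrete. By (16) it is a union of rays. *Hence it is either all of $\Lambda$ or empty.*

If $|b|\in E_M$, the set is all of $\Lambda$. As the index is zero, each $T_\lambda$ has a non-trivial kernel, which proves (ii).

If $|b|\notin E_M$, each $T_\lambda$ is invertible on $X$. By (15) it is then invertible on $Y$, with the inverse $I-(T_\lambda|_X)^{-1}K_\lambda$. This inverse is holomorphic in $\lambda$, and by (16) its norm depends only on $\arg\lambda$. Therefore
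$$
\|T_\lambda^{-1}\|_{Y\to Y}\le C(b,q,\vartheta),\qquad|\arg\lambda|\le\vartheta<\pi. \tag{17}
$$
Since $\|(\lambda-\Delta)^{-1}\|_{Y\to Y}\le C/|\lambda|$ in the same sector, (i) follows. This completes the proof of Theorem 2.

*Remark.* Obtaining sectorial bounds from dilations is standard for scale-invariant operators; see [MOSS] for scalar equations. Here the dilations also exclude isolated eigenvalues, which is what replaces an energy inequality.

## 5. Proof of Theorem 1.

We apply Theorem 2 for $M=1,2,\dots$ and set
$$
E=\bigcup_M\big(E_M\cap(M-1,M]\big).
$$
If $|b|\notin E$, then (17) holds for some $q\in(3,6)$. The rest follows Kato's scheme [K].

Let $Z$ be the space of continuous maps $w:(0,\infty)\to Y$ for which
$$
m(t)=t^\gamma\|w(t)\|_Y
$$
is bounded, with the norm $\sup m$. We recall that for $1<k<l<\infty$
$$
\|e^{t\Delta}f\|_l+t^{1/2}\|e^{t\Delta}\mathbb P\operatorname{div}F\|_l\le Ct^{-\frac32(\frac1k-\frac1l)}\big(\|f\|_{k,\infty}+\|F\|_{k,\infty}\big).
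$$

For $w\in Z$ we apply this with $l=3$, taking $\frac1k=\frac13+\frac1q$ for $U\otimes w$ and $k=\frac q2$ for $w\otimes w$. It shows that the integral in (4), which we denote by $W(t)$, converges in $L^3$, is continuous for $t>0$, and satisfies
$$
\|W(t)\|_3\le C\int_0^1\Big[(1-\rho)^{\gamma-1}\rho^{-\gamma}\,m(t\rho)+(1-\rho)^{2\gamma-1}\rho^{-2\gamma}\,m(t\rho)^2\Big]d\rho. \tag{18}
$$

Let $\Gamma$ consist of the rays $\arg\lambda=\pm\frac{3\pi}4$, oriented upwards. Define
$$
S(t)f=\frac1{2\pi i}\int_\Gamma e^{\lambda t}\,T_\lambda^{-1}(\lambda-\Delta)^{-1}f\,d\lambda,\qquad
R(t)F=\frac1{2\pi i}\int_\Gamma e^{\lambda t}\,T_\lambda^{-1}(G_\lambda*F)\,d\lambda.
$$
For $|\arg\lambda|\le\frac{3\pi}4$ and $2\le k<q$, Young's inequality gives
$$
\|(\lambda-\Delta)^{-1}f\|_Y\le C|\lambda|^{-1+\frac32(\frac1k-\frac1q)}\|f\|_{k,\infty},\qquad
\|G_\lambda*F\|_Y\le C|\lambda|^{-\gamma}\|F\|_{q/2,\infty}.
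$$
The second bound uses $\|G_\lambda\|_{q'}\le C|\lambda|^{-\gamma}$, which follows from (14) because $q>3$. By (17) the integrals converge in the operator norm, and
$$
\|S(t)f\|_Y\le Ct^{-\frac32(\frac1k-\frac1q)}\|f\|_{k,\infty},\qquad\|R(t)F\|_Y\le Ct^{\gamma-1}\|F\|_{q/2,\infty}. \tag{19}
$$
Both families are norm continuous for $t>0$ and preserve real fields. By Fubini's theorem and Cauchy's formula, their Laplace transforms at $\mu>0$ are $T_\mu^{-1}(\mu-\Delta)^{-1}$ and $T_\mu^{-1}(G_\mu*\,\cdot\,)$.

We claim that for $w\in Z$ and $w_0\in L^{3,\infty}$, equation (4) is equivalent to
$$
w(t)=S(t)w_0-\int_0^tR(t-s)\,(w\otimes w)(s)\,ds. \tag{20}
$$
Indeed, all terms of (4) and (20) are continuous functions of $t>0$ with values in $Y+L^3$, of size $O(1+t^{-\gamma})$. The Laplace transform of (4) is
$$
T_\mu\hat w(\mu)=(\mu-\Delta)^{-1}w_0-G_\mu*\widehat{w\otimes w}(\mu).
$$
Applying $T_\mu^{-1}$ we get the Laplace transform of (20). The claim follows from the injectivity of the transform.

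By (19) we have $\|S(\cdot)w_0\|_Z\le C_1\|w_0\|_{3,\infty}$. Since
$$
\int_0^t(t-s)^{\gamma-1}s^{-2\gamma}\,ds=Ct^{-\gamma},
$$
the bilinear map in (20) is bounded on $Z$, with some bound $C_2$.

If $4C_1C_2\varepsilon<1$, the contraction principle gives a solution with $\|w\|_Z\le2C_1\|w_0\|_{3,\infty}$. It is unique among the solutions with $\|w\|_Z<1/(2C_2)$, and it is divergence-free by (4). From (18) we get
$$
\|w(t)-e^{t\Delta}w_0\|_3\le C\|w_0\|_{3,\infty}.
$$
After decreasing $\varepsilon$ if necessary, this proves (i) and the bound in (ii).

Finally, let $w_0\in L^3$. For $f\in C_c^\infty$, estimate (19) with $k>3$ and with $k<3$ shows that $t^\gamma\|S(t)f\|_Y\to0$ as $t\to0$ and as $t\to\infty$. By density the same is true for $f=w_0$. From (20),
$$
m(t)\le t^\gamma\|S(t)w_0\|_Y+C\int_0^1(1-\rho)^{\gamma-1}\rho^{-2\gamma}\,m(t\rho)^2\,d\rho.
$$
If $m^*$ is the upper limit of $m$ at $0$ or at $\infty$, we obtain $m^*\le C\varepsilon\,m^*$. For small $\varepsilon$ this means $m^*=0$.

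By (18) and dominated convergence, $\|w(t)-e^{t\Delta}w_0\|_3\to0$ at both ends. In $L^3$ the field $e^{t\Delta}w_0$ tends to $w_0$ as $t\to0$ and to $0$ as $t\to\infty$. This gives (ii), and Theorem 1 is proved.

## 6. Open problems.

The obvious question left by Theorem 1 is the following.

*Is the set $E$ empty?*

By Theorem 2 it would be enough to exclude the single eigenvalue $\lambda=1$. The multipliers of Lemma 1 do not seem to do this, since the contribution of the term $\lambda w$ has no sign.

Our proof uses compactness and gives no information about the constants.

*How fast does the admissible size $\varepsilon$ of the perturbation decrease as $|b|\to\infty$?*

We expect the instability of parallel jets to appear here. It is also not known whether a large Landau solution attracts perturbations of arbitrary size in $L^2$, as the small ones do.

## Appendix 1.

We derive (9). In this appendix the operators are those of the standard metric $\bar g$ until we say otherwise. Let $f=2N^2-2$, so that $\nabla f=2N^2v$ and $\operatorname{div}v=-f$.

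For $w=r^{\sigma-1}(a+ke)$ and the pressure $r^{\sigma-2}p$, with $a,k,p$ defined on $S^2$, system (7) in polar coordinates reads
$$
\begin{aligned}
-\Delta_Ha+\nabla_va+\nabla_av+\sigma(f+1-\sigma)a+\nabla(p-2k)&=0,\\
-\Delta k-\sigma(\sigma+1)k+v\cdot\nabla k+a\cdot\nabla f-2v\cdot a+(\sigma-2)(fk+p)&=0,\\
\operatorname{div}a+(1+\sigma)k&=0.
\end{aligned}
$$
See [Sv], Appendix 1, for the calculation, and [JS], Section 2, for the linearized system with general dependence on $r$.

Let $\zeta=\operatorname{curl}a$. The Hodge Laplacian is $\Delta_Ha=\nabla\operatorname{div}a+J\nabla\zeta$. Since $v$ is closed, $\nabla_va+\nabla_av=\nabla(v\cdot a)+\zeta Jv$. We set
$$
H=p+v\cdot a+(\sigma-1)k,\qquad\zeta=N^2\omega,\qquad k=N^2h.
$$
Then $\nabla\zeta-\zeta v=N^2\nabla\omega$, and the first equation becomes the first equation of (9).

In the second equation we use
$$
-\Delta k+v\cdot\nabla k=-\operatorname{div}(N^2\nabla h)+fk
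$$
and express $p$ through $H$. The result is
$$
-\operatorname{div}(N^2\nabla h)+(2N^2-\sigma)\,v\cdot a+2\big((\sigma-1)N^2-\sigma^2\big)N^2h+(\sigma-2)H=0.
$$

When we pass from $\bar g$ to $g=N^2\bar g$, the differential of a function and the action of $J$ on one-forms do not change. The divergence, the curl and the scalar product of one-forms are divided by $N^2$. Dividing the second and third equations by $N^2$, we obtain (9).

## Appendix 2.

We prove (13). Everything refers to the metric $g$, which has curvature one. The forms $I_0$ and $I_2$ have real coefficients, so for them it is enough to consider real $a$. We recall that $v=2\nabla N/N$ and $P^2+Q^2=|v|^2|a|^2$.

The trace-free tensor $a\otimes a-\frac12|a|^2g$ has divergence $\eta a+\omega Ja$. By (8), $\nabla(N^jv)$ equals $\frac{j-1}2N^jv\otimes v$ plus a multiple of $g$. Testing the divergence with $N^jv$ we get
$$
\int N^j(P\eta-Q\omega)=\frac{1-j}4\int N^j(P^2-Q^2). \tag{21}
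$$

Next, $\operatorname{div}\Sigma=\nabla\eta+J\nabla\omega+2a$ and $\Sigma:\nabla a=|\Sigma|^2$. Testing with $a$ gives
$$
\int|\Sigma|^2=\int\eta^2+\omega^2-2|a|^2. \tag{22}
$$
The formula for $I_2$ follows from (22) and from (21) with $j=0$, if we write
$$
-3P\eta+Q\omega=-(P\eta+Q\omega)-2(P\eta-Q\omega).
$$

We now test $\operatorname{div}\Sigma$ with $N^2a$. We have $\Sigma a=\nabla|a|^2+\omega Ja-\eta a$ and, by (8), $\Delta N^2=2-2N^2+N^2|v|^2$. Hence
$$
\int N^2|\Sigma|^2=\int N^2(\eta+P)^2+N^2(\omega+Q)^2+(2-4N^2)|a|^2. \tag{23}
$$
One integration by parts also gives
$$
\int N^2|\nabla\eta+2a|^2=\int N^2|\nabla\eta|^2-4N^2\eta(\eta+P)+4N^2|a|^2. \tag{24}
$$
Adding (22), (23), (24) and $\int N^2|\nabla\omega|^2$, and using (21) with $j=2$, we find that the right-hand side of the first line of (13) equals
$$
\int N^2\big(|\nabla\eta|^2+|\nabla\omega|^2\big)+(1-3N^2)\eta^2+(1+N^2)\omega^2+\tfrac32N^2P^2+\tfrac12N^2Q^2. \tag{25}
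$$

To see that $I_0$ is also given by (25), we need the cross terms $\int Q\,L\omega-P\,L\eta$. The rough Laplacians of $\nabla N$ and of $a$ are $-\nabla N$ and $\nabla\eta+J\nabla\omega+a$. Since $NP=2\nabla N\cdot a$ and $NQ=2J\nabla N\cdot a$, we get from (8)
$$
\begin{aligned}
\tfrac12\Delta(NP)&=\nabla N\cdot\nabla\eta-J\nabla N\cdot\nabla\omega+\eta\,\Delta N,\\
\tfrac12\Delta(NQ)&=\nabla N\cdot\nabla\omega+J\nabla N\cdot\nabla\eta+\omega\,\Delta N.
\end{aligned}
$$
The field $NJ\nabla N$ is divergence-free, and therefore
$$
\int N\eta\,\Delta(NP)-N\omega\,\Delta(NQ)=\int(N\Delta N-|\nabla N|^2)(\eta^2-\omega^2)=\int(1-N^2)(\eta^2-\omega^2).
$$
We have $-L\eta=N\Delta(N\eta)-N\eta\,\Delta N$, and similarly for $\omega$. Since $N\Delta N=2cN-2N^2$, identity (21) with $j=1$ and $j=2$ yields
$$
\int Q\,L\omega-P\,L\eta=\int(1-N^2)(\eta^2-\omega^2)-\tfrac12N^2(P^2-Q^2).
$$
Substituting this in the definition of $I_0$ we obtain (25).

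Finally, let $a$ be complex. Since $\bar a\cdot\nabla_va-v\cdot\nabla_{\bar a}a=\omega\bar Q$, we have
$$
\Sigma(v,\bar a)=\omega\bar Q+2\,v\cdot\nabla_{\bar a}a-\eta\bar P=\omega\bar Q+2\,\bar a\cdot\nabla P-2\nabla^2\varphi(\bar a,a)-\eta\bar P.
$$
The Hessian term is real. Hence
$$
\operatorname{Im}\int\Sigma(v,\bar a)=\operatorname{Im}\int\omega\bar Q-2P\bar\eta-\eta\bar P=I_1,
$$
and (13) is proved.
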